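# Transition to chaos in large random neural networks with reciprocally correlated synapses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Sompolinsky–Crisanti–Sommers network when the weights of reciprocal synapses have correlation $\eta$. For $\eta>0$ the mean-field limit is not Gaussian and has a memory of unknown range. We prove that for every $\eta\in[0,1)$ a transition to chaos occurs at the gain $g=1/(1+\eta)$. Below this value, perturbations decay exponentially. Above it, in a strip whose width does not depend on $\eta$, and for small random initial data and weak or no noise, the Lyapunov exponent is positive and nearby trajectories separate in logarithmic time. Without noise, the network also keeps a positive mean speed. The symmetric network slows down to rest at the same gains, so an arbitrarily weak asymmetry turns relaxation into chaos.

## 1 Introduction

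Cortical circuits contain very many neurons, coupled through synapses of widely varying strength, and they are irregularly active even without a stimulus. Sompolinsky, Crisanti and Sommers (SCS) [17] proposed that the first fact explains the second. Using dynamic mean-field theory, they predicted that a network of rate neurons with independent Gaussian weights becomes chaotic as soon as the disorder destabilizes the rest state. Calculations of this kind now reach the full Lyapunov spectrum [5].

The mathematical theory has mostly dealt with deriving the limit equations on a finite time interval. Building on Ben Arous and Guionnet [2], Cabana and Touboul [3] did so for networks with several populations and delays. They explored the transition to chaos formally and numerically, and named correlated weights among the main open directions. Limit equations for certain correlated weights were obtained later [8, 10], again on finite horizons.

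A prominent correlation in cortex is reciprocity: pyramidal cells are connected in both directions more often than chance predicts [18]. It is modelled by a correlation $\eta$ between $J_{ij}$ and $J_{ji}$. At $\eta=1$ the network descends an energy [12], and simulations show the aging typical of a spin glass. Crisanti and Sompolinsky [6] found in a solvable spherical model that any asymmetry destroys the glassy phase at positive temperature. For the SCS network, Martí, Brunel and Ostojic [14] noted that the mean-field equations have no closed solution once $\eta>0$, and their simulations could not decide whether nearly symmetric networks are glassy. Later numerical and mean-field studies support chaos for all $\eta<1$ [9, 15]. There is rigorous work on non-reciprocal spherical spin glasses [1], but we know of no proof of chaos for a sigmoidal network with reciprocal correlations.

This paper gives such a proof, for all $\eta<1$, in a fixed strip above the instability line. We start from the initial value problem and assume neither stationarity nor any decay of memory. Section 2 presents the model and the results. Section 3 analyzes the response functions of the limit process. Section 4 derives the dynamical consequences. Three technical proofs are in Appendix A.

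## 2 Mathematical setting

### 2.1 The partially symmetric neural network model

The potentials of $N$ neurons satisfy
$$dx^i_t=\Big(-x^i_t+\sum_{j=1}^N J_{ij}\,\phi(x^j_t)\Big)dt+\nu\,dB^i_t,\qquad \phi=\tanh, \tag{1}$$
where $\nu\ge0$ and the $B^i$ are independent Brownian motions. The weights are centered Gaussian, with
$$\mathbb E[J_{ij}J_{kl}]=\frac{g^2}{N}(\delta_{ik}\delta_{jl}+\eta\,\delta_{il}\delta_{jk}),\qquad g>0,\quad 0\le\eta\le1. \tag{2}$$
The $x^i_0$ are independent $\mathcal N(0,\sigma^2)$ variables. Weights, noise and initial data are independent. The control parameter is the right edge of the limiting spectrum of $J$,
$$\gamma=g(1+\eta).$$

For $\rho\in[0,1]$, let $x'$ solve (1) with the same weights and noise, starting from $\rho x_0+\sqrt{1-\rho^2}\,\tilde x_0$, where $\tilde x_0$ is an independent copy of $x_0$. With $|u|_N^2=N^{-1}\sum_i u_i^2$, we consider
$$\Lambda_N(t)=\frac1N\sum_{i,j}\Big(\frac{\partial x^i_t}{\partial x^j_0}\Big)^2,\qquad \Delta_{N,\rho}(t)=|x_t-x'_t|_N,\qquad v_N(t)=\Big|\frac{d}{dt}\phi(x_t)\Big|_N^2 .$$
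The last quantity is used only when $\nu=0$.

**Proposition 1.** *For each $t$, these quantities converge in probability as $N\to\infty$ to deterministic limits $\Lambda(t)$, $\Delta_\rho(t)$ and $v(t)$.*

As in [17], the Lyapunov exponent is the growth rate of $\Lambda(t)^{1/2}$.

### 2.2 Heuristic approach to the transition

This subsection is motivation and is not used in the proofs. In the limit, a neuron receives a Gaussian field, together with an echo of its own past output returned through reciprocal synapses. A perturbation travels along chains of such neurons, and $\Lambda$ sums the second moments of their transmission factors.

The activity itself travels along the same chains, but less efficiently, because the Gaussian Poincaré inequality is strict for nonlinear functions. Above threshold the activity does not die out. A fixed loss per link therefore forces $\Lambda$ to grow exponentially, provided the number of links is proportional to the elapsed time.

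Echoes could spoil this last condition, since they allow a single link to span a long time. Here the asymmetry enters: a signal sent out through $k$ synapses returns through the reverse ones with weight $\eta^k$.

### 2.3 Summary of the results

**Theorem 1.** *For all values of the parameters, $\Lambda(t)\le e^{2(\gamma-1)t}$. In particular the Lyapunov exponent is negative when $\gamma<1$.*

**Theorem 2.** *There is a universal $\varepsilon_0>0$ with the following property. Let*
$$0\le\eta<1,\qquad 1<g(1+\eta)\le1+\varepsilon_0,\qquad 0<\sigma\le\varepsilon_0 .$$
*Then there are positive constants $\lambda,c,K,\delta_*,\nu_0$ such that, for every $\nu\in[0,\nu_0]$:*

1. *$\Lambda(t)\ge c\,e^{2\lambda t}$ for all $t\ge0$.*
2. *For every $\rho<1$ there is a time $t\le K\big(1+\log\frac1{1-\rho}\big)$ at which $\Delta_\rho(t)\ge\delta_*$.*
3. *If $\nu=0$, then $\liminf_{T\to\infty}T^{-1}\int_0^Tv(t)\,dt>0$.*

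The hypothesis $\eta<1$ cannot be removed.

**Proposition 2.** *If $\eta=1$ and $\nu=0$, then $\int_0^\infty v(t)\,dt<\infty$.*

Fix a gain $g\in(\frac12,\frac{1+\varepsilon_0}2]$ and take $\nu=0$. The symmetric network then slows down to rest, whereas the network is chaotic for every $\eta\in(\frac1g-1,1)$, however close to $1$.

## 3 Mean-field limit and response functions

### 3.1 The limit equations

A *kernel* is a function $A(t,s)$ on $0\le s\le t$. Kernels are multiplied by composition, $(AA')(t,s)=\int_s^tA(t,u)A'(u,s)\,du$, and they act on functions and measures. A function of time inside a product acts by multiplication. For measures $\alpha,\beta$ we write $\beta A\alpha=\iint\beta(dt)A(t,s)\alpha(ds)$. Inequalities between kernels are pointwise. We put $G(t,s)=e^{-(t-s)}$, and $\|\cdot\|$ denotes the $L^2$ norm of a random variable.

**Proposition 3.** *There are continuous functions $C$ and $R$ with the following properties. Let $M=\eta gR$ and*
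$$W(ds)=x_0\,\delta_0(ds)+\xi_s\,ds+\nu\,dB_s,$$
*where $x_0\sim\mathcal N(0,\sigma^2)$, the process $\xi$ is centered Gaussian with covariance $g^2C$, and the three terms are independent. Define*
$$x=G(W+Mm),\quad m=\phi(x),\quad D=\phi'(x),\quad r=G+GMDr,\quad p=gDr. \tag{3}$$
*Then $C(t,s)=\mathbb E[m_tm_s]\ge0$, $R=\mathbb Ep$, and $0\le r(t,s)\le e^{2g(t-s)}$. Moreover:*

*(a) $\Lambda(t)=\|y_t\|^2$ with $y=r(z\delta_0+\zeta)$. Here $z$ is standard Gaussian, $\zeta$ is centered Gaussian with covariance $g^2\mathbb E[D_ty_tD_sy_s]$, and $z,\zeta,W$ are independent.*

*(b) The two copies of the network converge to the solutions $x,x'$ of (3) with inputs $U+V$ and $U+V'$, each distributed as $W$. The Gaussian inputs $U,V,V'$ are independent, and $V,V'$ have the pointwise nonnegative covariance*
$$(1-\rho)\sigma^2\,\delta_0\otimes\delta_0+\tfrac12g^2\,\mathbb E[(m_t-m'_t)(m_s-m'_s)].$$
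*In particular $\Delta_\rho(t)=\|x_t-x'_t\|$. The function $\chi_\rho(t)=\|G(m-m')(t)\|$ is jointly continuous in $(\rho,t)$.*

*(c) If $\nu=0$, then $v(t)=\|\dot m_t\|^2$.*

Propositions 1 and 3 are proved in Appendix A.1. From now on $x$ denotes the limit process, and $(r_i,p_i)$ are independent copies of $(r,p)$. Iterating the equation for the covariance of $\zeta$ gives
$$\Lambda(t)=\sum_{n\ge0}\|(r_0p_1\cdots p_n)(t,0)\|^2. \tag{4}$$

Solving the linear equation for $r(\cdot,s)$ from an intermediate time $\tau$ gives
$$r(t,s)=r(t,\tau)r(\tau,s)+\eta\int_\tau^t\!\!\int_s^\tau r(t,u)R(u,u')p(u',s)\,du'\,du. \tag{5}$$
Since $r\ge G$, it follows that
$$A(t,s)\ge e^{-(\tau-s)}A(t,\tau),\qquad s\le\tau\le t, \tag{6}$$
for $A=G,r,p$. The same holds for their conditional expectations, convex combinations and products. Likewise, if $A$ is $G$ times a nonnegative kernel, then $A(t,s)\ge e^{-(t-\tau)}A(\tau,s)$.

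### 3.2 A priori estimates

The kernel $r(t,s)$ is the derivative of $x_t$ with respect to the input at time $s$. Identify the Cameron–Martin space with the linear span of an independent copy $W^*$ of $W$. The Malliavin gradients are then $\nabla x=rW^*$ and $\nabla m=g^{-1}pW^*$. Both $x$ and $m$ are odd in $W$, hence centered.

For a centered functional $F$, the Wiener chaos expansion gives
$$\|\mathbb E\nabla F\|^2\le\|F\|^2\le\|\mathbb E\nabla F\|^2+\tfrac12\|\nabla F-\mathbb E\nabla F\|^2,$$
where $\mathbb E$ acts on $W$ only. This contains the Poincaré inequality $\|F\|\le\|\nabla F\|$. Put
$$q=R+\tfrac34(p-R)\ge0 .$$
For every deterministic finite measure $\beta$ with bounded support, we obtain
$$\|\beta Rm\|\le g^{-1}\|\beta RW\|\le\|\beta m\|\le g^{-1}\|\beta qW^*\|. \tag{7}$$

Because $C\ge0$, the norms $\|\beta m\|$ and $\|\beta W\|$ are increasing functions of $\beta\ge0$. More generally, let $A,A'$ be random kernels bounded in absolute value by deterministic kernels $\bar A,\bar A'$. Let $Y$ be a process with $\|Y_s\|\le b$ for $s\le t$, and suppose all three are independent of $W^*$. Expanding the square gives
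$$\|AYA'W^*(t)\|\le b\,\|\bar A\bar A'W(t)\|. \tag{8}$$

By (3), $p=\sum_{k\ge1}gD(GMD)^{k-1}G$. At $(t,s)$, the $k$-th term is the integral of
$$\Pi=D_{u_1}\cdots D_{u_k},\qquad t=u_1\ge\dots\ge u_k\ge s,$$
against a deterministic nonnegative measure of mass $\bar p^{(k)}(t,s)$, where $\bar p^{(k)}=g(GM)^{k-1}G$.

Let $\Gamma_d=\sum_{k\ge0}(dGM)^kG$ be the response when $D$ is replaced by the constant $d$, and let $\Gamma=\Gamma_1\ge r$. Since $\log D\ge-x^2$, Jensen's inequality shows that
$$R(t,s)\ge gd\,\Gamma_d(t,s)\qquad\text{if }\|x\|^2\le\log(1/d)\text{ on }[s,t]. \tag{9}$$

*Conventions.* In the rest of Section 3, in the proofs of Theorem 2, and in Appendix A.2, we assume the hypotheses of Theorem 2. We put $\varepsilon=\gamma-1$ and assume $\nu\le\varepsilon^2$. Thus $\frac12\le g\le2$. The letter $\kappa$ denotes universal constants, and $\varepsilon_0$ is decreased finitely many times. The constants $K,c>0$ may depend on $(g,\eta,\sigma)$, but not on $\nu$, $\rho$ or time. We write
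$$w=Gm,\qquad a_t=\|m_t\|,\qquad a_*=3\sqrt{\varepsilon_0}.$$

**Lemma 1.** *We have $\|x_t\|\le a_*$ for all $t$, and $\|w_t\|\ge c$ for $t\ge1$. There is $T_0$, independent of $\nu$, such that*
$$\|x_t\|\le3\sqrt\varepsilon\quad\text{and}\quad a_t\ge a_-:=\varepsilon^\kappa\qquad\text{for }t\ge T_0 .$$

The proof is in Appendix A.2. The next lemma bounds the random response by powers of its mean, uniformly in $\eta$.

**Lemma 2.** *Let $S=\sum_{j\ge0}2^{-j}R^j$. Then $R\ge G/3$ and*
$$p\le g\Gamma\le\sum_{k\ge1}(6/5)^{k-1}\bar p^{(k)}\le2RS. \tag{10}$$

*Proof.* By Lemma 1, (9) holds everywhere with $d=24/25$. This gives $R\ge gdG\ge G/3$ and $(\frac65-d)\Gamma_dM\le R^2/4$. The sum in (10) is $g\Gamma_{6/5}$, and the resolvent identity gives
$$g\Gamma_{6/5}=g\sum_{j\ge0}\big((\tfrac65-d)\Gamma_dM\big)^j\,\Gamma_d\le d^{-1}\sum_{j\ge0}4^{-j}R^{2j+1}\le2RS.\qquad\square$$

### 3.3 Chains of neurons and the effect of asymmetry

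Define
$$Z_n=Gp_1\cdots p_n,\qquad z_n(t,s)=\|Z_n(t,s)\|,\qquad \ell(t)^2=\sum_{n\ge0}z_n(t,0)^2 .$$
By (4), $\Lambda\ge\ell^2$. Also $\ell(0)=1$ and $\ell(t)\ge e^{-(t-s)}\ell(s)$. Proposition 3 gives the crude bound
$$Z_n(t,s)\le e^{4(t-s)}\,\frac{(2(t-s))^n}{n!}. \tag{11}$$

We often use the following *averaging principle*. In a product of independent kernels, replacing a factor $p_i$ by $q_i$, or replacing any factor by its mean, does not increase the $L^2$ norm of an entry. Indeed, the entry is linear in that factor.

The next lemma is an analogue of Haagerup's inequality [11]. It is where $\eta<1$ enters.

**Lemma 3.** *Let $\theta=\sqrt{(1+\eta)/2}<1$. There are $c_l\ge0$ with $\sum_lc_l\theta^{-l}\le K$ such that, for $s<\tau<t$,*
$$z_n(t,s)\le\sum_{l\ge0}c_l\sum_{a+b=n+l}z_a(t,\tau)\,z_b(\tau,s).$$

*Proof.* Multiply (5) by $gD_t$ and take expectations. Write the inner $R$ as the mean of a new copy of $p$, and repeat. For $u>\tau>u'$ this gives
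$$R(u,u')=\sum_{k\ge0}\eta^k\,\mathbb E\big[(p'_0\cdots p'_k)(u,\tau)\,(r'_kp'_{k-1}\cdots p'_0)(\tau,u')\big], \tag{12}$$
where primes denote fresh copies. The remainder tends to zero by the factorial bound on the volume of a simplex.

In the integral defining $Z_n(t,s)$, exactly one factor straddles $\tau$. If it is $G$, the contribution has norm $z_0(t,\tau)z_n(\tau,s)$.

If it is $p_i$, bound it by $2\sum_j2^{-j}R^{j+1}$ using (10). One of the $j+1$ factors $R$ straddles $\tau$; suppose $h$ of them precede it. Apply (12) to that factor, and use Cauchy–Schwarz in the primed copies. Since the remaining factors on the two sides are independent, the $k$-th term has norm at most
$$2^{1-j}\eta^k\,\big\|(Gp_1\cdots p_{i-1}R^hp'_0\cdots p'_k)(t,\tau)\big\|\;\big\|(r'_kp'_{k-1}\cdots p'_0R^{j-h}p_{i+1}\cdots p_n)(\tau,s)\big\|.$$
By averaging, the first norm is at most $z_a(t,\tau)$ with $a=i+h+k$. Since $r=G+\eta GRp$, the second is at most $(z_b+z_{b+2})(\tau,s)$ with $b=n-i+j-h+k$.

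Here $a+b=n+j+2k$, and for fixed $(j,h,k)$ different values of $i$ give different values of $a$. Finally,
$$\sum_{j,k}(j+1)(2\theta)^{-j}(\eta/\theta^2)^k<\infty.\qquad\square$$

Put $F=\sum_n\theta^nz_n$. Lemma 3 and Young's convolution inequality give
$$F(t,s)\le K\,F(t,\tau)F(\tau,s),\qquad \ell(t)\le K\,\ell(\tau)\sum_nz_n(t,\tau). \tag{13}$$
In particular, by (11), $\ell(t)\le K\ell(\tau)$ when $0\le t-\tau\le1$.

We can now show that chains with few links are negligible.

**Lemma 4.** *For all $n$ and $s\le t$,*
$$z_n(t,s)\le K\min\big\{1,\ \theta^{-n}e^{-c(t-s)}\big\}\,\frac{\ell(t)}{\ell(s)} .$$

*Proof.* In $Z_{n+b+1}$, replace $p_{n+1}$ by $R\ge G/3$. With $Z'_b$ an independent copy of $Z_b$, we get
$$z_{n+b+1}(t,0)\ge\tfrac13\Big\|\int_0^tf\Big\|,\qquad f(u)=Z_n(t,u)Z'_b(u,0)\ge0 .$$
For $1\le\tau\le t$, (6) and the remark following it give
$$\int_{\tau-1}^\tau f\ge e^{-1}Z_n(t,\tau)Z'_b(\tau-1,0).$$
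Square, take expectations, sum over $b$, and use $\ell(\tau)\le K\ell(\tau-1)$. This yields $z_n(t,\tau)\ell(\tau)\le K\ell(t)$. For $\tau\le1$ the same bound follows directly from (6).

We also have $\int_1^t(\int_{\tau-1}^\tau f)^2d\tau\le(\int_0^tf)^2$. The same steps therefore give
$$\int_1^tz_n(t,\tau)^2\ell(\tau)^2\,d\tau\le K\ell(t)^2\qquad\text{for every }n .$$
Set $\tilde F(t,s)=F(t,s)\ell(s)/\ell(t)$. By Minkowski's inequality, $\int_1^t\tilde F(t,\tau)^2d\tau\le K$.

We conclude as in Datko's theorem [7]. If $L$ is a large constant and $t-s>L+1$, some $\tau\in[t-L,t-1]$ makes $\tilde F(t,\tau)$ so small that (13) gives $\tilde F(t,s)\le\frac12\tilde F(\tau,s)$. For $t-s\le L+1$, $\tilde F$ is bounded by (11). Iterating gives $\tilde F(t,s)\le Ke^{-c(t-s)}$, and $z_n\le\theta^{-n}F$. $\square$

### 3.4 The effect of the nonlinearity

The kernels $p$ and $q$ have the same mean, and $p$ fluctuates more. We show that this produces a definite gain on any time window.

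**Lemma 5.** *There is $c_1\in(0,\frac1{10}]$, independent of $\nu$, with the following property. Let $L\ge1$, and let $I\subset[T_0,\infty)$ be an interval of length at most $L$. Put $\delta=c_1/L$ and $\hat p=p+\frac\delta{16}RS$. Then for all finite nonnegative measures $\alpha,\beta$ on $I$,*
$$(1+\delta)\,\|\beta q\alpha\|\le\|\beta\hat p\alpha\| .$$

*Proof.* We bound $\operatorname{Var}(\beta p\alpha)$ from below by measuring how its mean reacts to a dilation of the input.

*Step 1: Gaussian approximation.* Let $X=\Gamma W$. By (7), $\|R^{j+1}W(t)\|\le ga_t$ for every $j\ge0$. With (10), this gives
$$\|X_t\|\le4a_t,\qquad \|\Gamma MX(t)\|\le16a_t. \tag{14}$$
Thus $x_t$ is a centered Lipschitz function of $W$ with constant $4a_t$. Gaussian concentration gives $\mathbb Ex_t^4\le\kappa a_t^4$.

We have $\Gamma-r=\Gamma M(1-D)r$ and $\|1-D_s\|=\|m_s^2\|\le a_*$. By Poincaré's inequality, (8) and (14),
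$$\|x_t-X_t\|\le\|\nabla x_t-\nabla X_t\|\le16a_*a_t. \tag{15}$$

*Step 2: dilation.* The identity $X=G(W+MX)$ shows that $t\mapsto X_t$ is uniformly continuous in $L^2$. Let $E$ be spanned by the $X_t$ for $t$ in a fine grid of $I$. We can arrange that $\dim E\le KL$ and that $X_t$ lies within $a_*a_t$ of $E$ for all $t\in I$.

Let $(e_i)$ be an orthonormal basis of $E$, and put $\mathcal L\Phi=\sum_ie_i\langle\nabla\Phi,\nabla e_i\rangle$. Gaussian integration by parts gives $\mathbb E\mathcal L\Phi=\mathbb E[\Phi\sum_i(e_i^2-1)]$. Hence
$$|\mathbb E\mathcal L\Phi|^2\le2\dim E\cdot\operatorname{Var}\Phi. \tag{16}$$

The variable $\mathcal Lx_t$ is odd in $W$, so it is centered. With $P_E$ the projection on the copy of $E$ in the span of $W^*$, its gradient is
$$\nabla\mathcal Lx_t=P_E\nabla x_t+\big(rM\,(\phi''(x)\mathcal Lx)\,rW^*\big)(t).$$
Since $|\phi''|\le1$, the last term has norm at most $16a_t\sup_{s\le t}\|\mathcal Lx_s\|$, by (8) and (14). This supremum is finite. Poincaré's inequality then bounds it by $8a_*$, provided $16a_*\le\frac12$. Applying Poincaré's inequality to $\mathcal Lx_t-X_t$, and using (15) and the choice of $E$, we find
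$$\|\mathcal Lx_t-x_t\|\le\kappa a_*a_t\qquad(t\in I). \tag{17}$$

*Step 3: the sign.* Let $\Pi=D_{u_1}\cdots D_{u_k}$ with all $u_i\in I$. Since $\phi''=-2\phi\phi'$,
$$\mathcal L\Pi=-2\Pi\sum_im_{u_i}\mathcal Lx_{u_i}.$$
From $x\phi(x)\ge\phi(x)^2$ and (17),
$$\mathbb E[\Pi\,m_{u_i}\mathcal Lx_{u_i}]\ge\mathbb E[\Pi\,m_{u_i}^2]-\kappa a_*a_{u_i}^2 .$$
Apply Jensen's inequality under the probability density $m_{u_i}^2/a_{u_i}^2$. Using $\log D\ge-x^2$, the fourth moment bound and $a_{u_j}^2\le9\varepsilon$, we get $\mathbb E[\Pi m_{u_i}^2]\ge a_{u_i}^2e^{-\kappa k\varepsilon}$.

For small $\varepsilon_0$ it follows that $-\mathbb E\mathcal L\Pi\ge a_-^2$ when $k\le\varepsilon^{-1/2}$, and that $-\mathbb E\mathcal L\Pi\ge-k$ for all $k$. Since $\mathbb E\Pi\le1$, on $I\times I$ we have
$$-\mathbb E\mathcal Lp\ge a_-^2R-\sum_{k>\varepsilon^{-1/2}}(k+1)\bar p^{(k)}\ge a_-^2\Big(R-\frac{RS}{32}\Big).$$
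For the last inequality, (10) bounds the sum by $\kappa(9/10)^{\varepsilon^{-1/2}}RS$, while $a_-$ is a fixed power of $\varepsilon$.

*Step 4: conclusion.* Put $\mu=\beta R\alpha$, $\mu'=\beta RS\alpha$ and $\mathsf v=\operatorname{Var}(\beta p\alpha)$. Then
$$\|\beta q\alpha\|^2=\mu^2+\tfrac9{16}\mathsf v,\qquad \|\beta\hat p\alpha\|^2=\big(\mu+\tfrac\delta{16}\mu'\big)^2+\mathsf v .$$
If $\mu'\ge16\mu$, the claim is immediate. Otherwise Step 3 and (16) give $\mathsf v\ge a_-^4\mu^2/(8\dim E)\ge c\mu^2/L$. The claim then holds for $c_1$ small enough. $\square$

To accumulate this gain we must confine each link of a chain to a window. We use a coarse-graining in the spirit of the theory of directed polymers [13].

Consider sequences $t\ge t_0\ge\dots\ge t_n=s$. A *tube of width $L$* is given by a set $\mathcal J\subset\{1,\dots,n\}$ with $|\mathcal J|\ge3n/4$, and by intervals $I_j$, $j\in\mathcal J$, of length at most $L$. It consists of the sequences with $t_{j-1},t_j\in I_j$ for all $j\in\mathcal J$.

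**Lemma 6.** *Given $H\ge1$ and $c_2>0$, there are a finite set $\Omega$ of positive integers and an integer $n_0$ with the following property. If $n\ge n_0$ and $t-s\le Hn$, all such sequences are covered by families $\mathcal T_\omega$, $\omega\in\Omega$, where $\mathcal T_\omega$ consists of at most $e^{c_2n/\omega}$ tubes of width $25H\omega$.*

The proof is in Appendix A.3. Let $z^q_n(t,s)=\|(Gq_1\cdots q_n)(t,s)\|$.

**Proposition 4.** *For all $s\le t$,*
$$\sum_{n\ge0}z^q_n(t,s)^2\le Ke^{-c(t-s)}\,\frac{\ell(t)^2}{\ell(s)^2}.$$

*Proof.* By averaging, $z^q_n\le z_n$. By Lemma 4, for a large constant $H$ and any fixed $n_0$, the terms with $n\le\max\{n_0,(t-s)/H\}$ obey the bound. It remains to show that $z^q_n(t,s)\le Ke^{-cn}\ell(t)/\ell(s)$ for larger $n$.

Apply Lemma 6 with $c_2=c_1/(200H)$, and write
$$(Gq_1\cdots q_n)(t,s)=\int G(t,t_0)\,q_1(t_0,t_1)\cdots q_n(t_{n-1},t_n)\,dt_0\cdots dt_{n-1}.$$
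The integrand is nonnegative, so we may bound the integral tube by tube.

First consider the tubes in which more than $n/4$ of the intervals meet $[0,T_0)$. Their sequences have at least $n'=\lfloor n/4\rfloor-1$ free points in $[0,T_0+25H\max\Omega]$. The set of such sequences has volume at most $K^n/n'!$, and the integrand is at most $2^ne^{4Hn}$. Since $\ell(t)/\ell(s)\ge e^{-Hn}$, they contribute at most $Ke^{-n}\ell(t)/\ell(s)$.

Now take any other tube in $\mathcal T_\omega$, and put $\delta=c_1/(25H\omega)$. Replace the $q_j$ by $\hat p_j$ one at a time, conditioning on all the other factors. For at least $n/2$ indices, Lemma 5 applies and the norm is multiplied by at least $1+\delta$. For the other indices the norm does not decrease. Then remove the tube constraint.

Each $\hat p_j$ is a nonnegative combination of $p_j$ and powers of $R$, with total weight $1+\delta/8$. By averaging and Lemma 4, the norm of the contribution of the tube is therefore at most
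$$(1+\delta)^{-n/2}(1+\delta/8)^n\sup_jz_j(t,s)\le Ke^{-\delta n/4}\,\frac{\ell(t)}{\ell(s)} .$$
The family $\mathcal T_\omega$ has at most $e^{\delta n/8}$ members, and $\Omega$ is finite. Summing concludes the proof. $\square$

## 4 Dynamics and phase transition

### 4.1 The Lyapunov exponent

*Proof of Theorem 1.* The process $y$ of Proposition 3 solves $\dot y=-y+\zeta+MDy$ with $\|y_0\|=1$. We have $\|\zeta_t\|=g\|D_ty_t\|\le g\|y_t\|$. Moreover $\mathbb E[D_ty_t\mid\zeta]=g^{-1}(R\zeta)(t)$, and this variable has the same norm as $(RDy)(t)$. Hence $\|(MDy)(t)\|\le\eta g\|y_t\|$. It follows that $\frac d{dt}\|y_t\|^2\le2(\gamma-1)\|y_t\|^2$. $\square$

*Proof of Theorem 2, part 1.* Let $m^*$ be an independent copy of $m$. The last inequality in (7) reads
$$\|\beta m\|^2\le\|\beta qm^*\|^2+g^{-2}\Big(\sigma^2\|(\beta q)(0)\|^2+\nu^2\int\|(\beta q)(s)\|^2ds\Big).$$
Start from $\beta=G(t,\cdot)$ and iterate. The remainder tends to zero by (11), so
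$$\|w_t\|^2\le g^{-2}\sum_{n\ge1}\Big(\sigma^2z^q_n(t,0)^2+\nu^2\int_0^tz^q_n(t,s)^2\,ds\Big).$$
For $t\ge1$ the left side is bounded below, by Lemma 1. Proposition 4 thus gives
$$\ell(t)^{-2}\le Ke^{-ct}+K\nu^2\int_0^te^{-c(t-s)}\ell(s)^{-2}\,ds .$$
This also holds for $t\le1$, where $\ell\ge e^{-1}$. Gronwall's lemma gives $\ell(t)^{-2}\le Ke^{-(c-K\nu^2)t}$. Hence there are $\lambda,\nu_0>0$ such that
$$\ell(t)\ge c\,e^{\lambda t}\qquad\text{for all }t\ge0,\ \nu\le\nu_0. \tag{18}$$
Since $\Lambda\ge\ell^2$, the claim follows. $\square$

### 4.2 Separation of nearby trajectories

We use the notation of Proposition 3(b), and write $\chi=\chi_\rho$ and $\check p=\mathbb E[p\mid U]$. Let $\check z_n$ be defined like $z_n$, with independent copies of $\check p$ in place of $p$.

Put $b=m-m'$, and let $b^*$ be an independent copy of $b$. Conditionally on $U$, bound the variance of $\beta m$ from below by its first chaos in $V$. This gives
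$$\|\beta b\|^2\ge\|\beta\check p\,b^*\|^2+2g^{-2}(1-\rho)\sigma^2\|(\beta\check p)(0)\|^2. \tag{19}$$
Since $\mathbb E\check p=R\ge G/3$, we obtain $\chi(1)\ge c\sqrt{1-\rho}$ and $\|GRb(t)\|\le\chi(t)$. By (3), therefore,
$$\Delta_\rho(t)\le\sigma\sqrt{2(1-\rho)}+2\chi(t),\qquad \chi(t)\le\sup_{s\le t}\Delta_\rho(s). \tag{20}$$

**Lemma 7.** *There is $\delta_*>0$ such that, if $t\ge1$ and $\chi\le\delta_*$ on $[0,t]$, then*
$$\chi(u)\,\frac{\ell(t)}{\ell(u)}\le Ke^{\lambda(t-u)/4}\,\chi(t)\qquad\text{for }0\le u\le t-1 .$$

*Proof.* Let $\delta=\sup_{[0,t]}\Delta_\rho$. By (20) and the lower bound on $\chi(1)$, we have $\delta\le K\delta_*$.

Apply (19) $n+1$ times, starting from $\beta=G(t,\cdot)$. Replace the last factor by $R\ge G/3$, which is allowed because the covariance of $b$ is nonnegative. Keep only the times in $[u,u+1]$ and use (6). This gives
$$\chi(t)\ge\tfrac13\|(G\check p_1\cdots\check p_nGb^*)(t)\|\ge\tfrac1{3e}\,\check z_n(t,u+1)\,\chi(u). \tag{21}$$

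Next we compare $\check p$ with $p$. For a product $\Pi$ of $k$ slopes at times in $[0,t]$, and its counterpart $\Pi'$ for $x'$,
$$\|\Pi-\mathbb E[\Pi\mid U]\|\le\|\Pi-\Pi'\|\le k\delta .$$
By (10), $\|\beta(p-\check p)\alpha\|\le\kappa\delta\,\beta RS\alpha$ for nonnegative $\alpha,\beta$ on $[0,t]$. Orthogonality then gives $\|\beta p\alpha\|\le\|\beta(\check p+\kappa\delta RS)\alpha\|$. Replacing the factors one at a time and averaging, we get
$$z_n(t,u+1)\le(1+\kappa\delta)^n\sup_j\check z_j(t,u+1).$$

By (11), the terms with $n>\kappa(t-u)$ in $\sum_nz_n(t,u+1)$ add up to at most $z_0(t,u+1)$. So (13) gives
$$\ell(t)\le K(t-u)\,e^{\kappa\delta(t-u)}\,\ell(u)\,\sup_j\check z_j(t,u+1).$$
Combine this with (21), and choose $\delta_*$ so small that $\kappa\delta\le\lambda/8$. $\square$

*Proof of Theorem 2, part 2.* Suppose that $t\ge2$ and $\chi\le\delta_*$ on $[0,t]$. Lemma 7 with $u=1$, together with (18), gives $\sqrt{1-\rho}\,e^{3\lambda t/4}\le K$. Thus $\chi$ exceeds $\delta_*$ by time $K(1+\log\frac1{1-\rho})$. By (20), so does $\Delta_\rho$. $\square$

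### 4.3 Sustained activity versus relaxation

*Proof of Theorem 2, part 3.* Call an integer $t$ a *record* if $\log\ell(t)-\lambda t/2$ is at least as large as at all earlier integers. The running maximum increases by at most $K$ at each record, and it grows linearly by (18). Hence the records have positive lower density. At a record $t$,
$$\ell(u)\le Ke^{-\lambda(t-u)/2}\,\ell(t)\qquad\text{for all real }u\le t .$$

Let $\delta_0=\min\{\delta_*,\chi_0(1)\}>0$, and let $t\ge1$ be a record. Since $\chi_1=0$, continuity provides $\rho$ with $\max_{[0,t]}\chi_\rho=\delta_0$. Lemma 7 gives
$$\chi_\rho(u)\le K\delta_0\,e^{-\lambda(t-u)/4}\qquad\text{for }u\le t-1 .$$
So there is $L$, independent of $t$, such that $\chi_\rho\le\delta_0/2$ on $[0,t-L]$. If $t\ge L$, the function $\chi_\rho$ therefore varies by at least $\delta_0/2$ on $[t-L,t]$.

Now $\chi_\rho=\|w-w'\|$, and $w'$ has the same law as $w$. Hence $\int_{t-L}^t\|\dot w_s\|\,ds\ge\delta_0/4$. Summing over records gives $\int_0^T\|\dot w_s\|\,ds\ge cT$ for large $T$.

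Finally, $\dot w_t=e^{-t}m_0+(G\dot m)(t)$. Thus $\int_0^T\|\dot m_s\|\,ds\ge cT-1$, and Cauchy–Schwarz concludes. $\square$

*Proof of Proposition 2.* In the finite network, put $m^i=\phi(x^i)$ and consider Hopfield's energy [12],
$$\mathcal E=-\tfrac12\,m\cdot Jm+\sum_i\int_0^{m^i}\operatorname{artanh}(u)\,du .$$
For symmetric $J$ we have $\dot{\mathcal E}=-\sum_i\phi'(x^i)(\dot x^i)^2\le-Nv_N$. The oscillation of $\mathcal E/N$ is at most $\|J\|_{\rm op}+\log2$, which is bounded in probability. Fatou's lemma concludes. $\square$

## 5 Discussion

The transition to chaos of SCS persists under reciprocal correlations of any strength $\eta<1$, and it takes place exactly where the rest state loses stability. The width of the proven chaotic strip is uniform in $\eta$. Near threshold, the relaxational behavior of the symmetric network is therefore destroyed by any asymmetry, as the spherical model of [6] suggested.

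The proof never solves the mean-field equations and does not need an absolute bound on the range of their memory. Lemma 4 controls memory only relative to the growth of perturbations. This suffices, because long memory then itself implies fast growth.

The result has limits, which we state plainly.

- It does not cover large gains or large initial data. Small amplitude is used to dominate the response in Lemma 2 and to obtain a sign in Lemma 5.
- Negative $\eta$ is excluded, because the response is then no longer positive.
- As in [17], the limit $N\to\infty$ is taken before $t\to\infty$.
- We do not prove convergence to a stationary state or decay of the autocorrelation. Part 3 of Theorem 2 rules out the slowing down to rest seen at $\eta=1$, but not every conceivable form of aging.

Extensions to the multi-population and delayed networks of [3] also remain open.

## Appendix A Proofs

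### A.1 Proof of Propositions 1 and 3

We pass through an Euler scheme, as in [4], and use Yang's Master Theorem [19] in the following form.

*Let $\mathbf A$ have independent $\mathcal N(0,g^2/N)$ entries. Start from finitely many vectors with i.i.d. jointly Gaussian coordinates, independent of $\mathbf A$. Generate finitely many further vectors by smooth, polynomially bounded coordinatewise maps and by multiplication by $\mathbf A$ or $\mathbf A^\top$. Then the average over coordinates of any polynomially bounded function of these vectors converges almost surely to its expectation under the following rules.*

*Coordinatewise maps act on the limit variables $\mathsf Z^u$. A product $\mathbf Au$ is represented by*
$$\hat{\mathsf Z}^{\mathbf Au}+g^2\sum_{u'}\mathsf Z^{u'}\,\mathbb E\big[\partial\mathsf Z^u/\partial\hat{\mathsf Z}^{\mathbf A^\top u'}\big],$$
*where the sum runs over the earlier products $\mathbf A^\top u'$. The rule for $\mathbf A^\top$ is symmetric. The two families $\hat{\mathsf Z}^{\mathbf A\cdot}$ and $\hat{\mathsf Z}^{\mathbf A^\top\cdot}$ are centered Gaussian with covariance $g^2\mathbb E[\mathsf Z^u\mathsf Z^{u'}]$. They are independent of each other and of the initial variables.*

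Write $J=a\mathbf A+b\mathbf A^\top$ with $a,b\ge0$, $a^2+b^2=1$ and $2ab=\eta$. This has covariance (2). A product $Ju$ is then represented by
$$\xi^u+\eta g^2\sum_{u'}\mathsf Z^{u'}\,\mathbb E[\partial\mathsf Z^u/\partial\xi^{u'}],$$
where the $\xi^u$ are Gaussian with covariance $g^2\mathbb E[\mathsf Z^u\mathsf Z^{u'}]$.

Apply this to the Euler scheme of step $h<1$ for $x$, for $x'$, and for the tangent vector $y$. The latter solves $\dot y=-y+J\phi'(x)y$ from an independent standard Gaussian vector $z$. Induction on the time step gives three facts.

- Each of $x,x'$ is an odd increasing function of its own input only, and solves the discrete version of (3). Its covariance $C$ is nonnegative by Pitt's theorem [16]: increasing functions of a Gaussian vector with nonnegative covariances are nonnegatively correlated.
- If the inputs so far have the form $U+V$ and $U+V'$, then $m,m'$ are conditionally independent and identically distributed given $U$. The covariance of $\mathbb E[m\mid U]$ and the mean conditional covariance of $m$ are positive semidefinite. The latter is pointwise nonnegative by Pitt's theorem. This extends the decomposition in (b) by one step.
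- The variable $y$ is linear in $z$ and in the field $\zeta$ generated by $Dy$. Hence $Dy$ is uncorrelated with $m,m'$, and its derivatives with respect to their fields have mean zero. So $\zeta$ is independent of those fields, no cross terms arise, and the discrete version of (a) holds.

The discrete response is dominated by the solution of $\dot f=g^2f*f$ with $f(0)=1$. The coefficients of this power series are Catalan numbers, so $f(t)\le e^{2gt}$. On bounded time intervals, all moments are therefore bounded uniformly in $h$. The discrete equations then make the covariance and mean response kernels equicontinuous.

Choose a subsequence $h\to0$ along which $C$ and $R$ converge locally uniformly, and for each $\rho$ a further subsequence for the covariance of $V$. Gronwall's lemma gives convergence in law of the discrete processes, with their moments, to processes satisfying (3) and (a)–(c). The series (4) passes to the limit term by term, by the factorial bound.

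It remains to compare the scheme with the network. With probability tending to one, $\|J\|_{\rm op}\le3g$. On a bounded interval, the Euler errors for $x$ and $x'$ are then $O(\sqrt h)$ in the norm $|\cdot|_N$. The only additional error term for $y$ satisfies
$$\big|(\phi'(x)-\phi'(x^h))\,y^h\big|_N^2\le|x-x^h|_N\Big(\frac1N\sum_i(y^{h,i})^4\Big)^{1/2}.$$
The last factor has a limit as $N\to\infty$ that is bounded uniformly in $h$. The same estimate applies to $\phi'(x)\dot x$ when $\nu=0$. So all errors vanish as $N\to\infty$ and then $h\to0$.

The Jacobian of the flow has bounded operator norm and is independent of $z$. Hence $|y_t|_N^2-\Lambda_N(t)\to0$ in probability. This proves Proposition 1, with limits that do not depend on the subsequence. Finally, $\chi_\rho(t)$ is a limit of finite-$N$ distances, so its continuity follows from the Lipschitz dependence of (1) on initial data. $\square$

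### A.2 Proof of Lemma 1

*Upper bounds.* The function $u\mapsto\tanh^2\sqrt u$ is concave, so $a_s\le\tanh\|x_s\|$. By (3) and (7),
$$\|x_t\|\le\sigma e^{-t}+\nu+\gamma\int_0^te^{-(t-s)}\tanh\|x_s\|\,ds,\qquad \|x_t\|\le\sigma e^{-t}+\nu+\gamma\|w_t\|. \tag{22}$$
So $\|x_t\|$ is bounded by the solution of $\dot f=-f+\varepsilon^2+\gamma\tanh f$ with $f(0)=\sigma+\varepsilon^2$. Since $\tanh f\le f-f^3/4$ for $0\le f\le\frac12$, the positive equilibrium is smaller than $3\sqrt\varepsilon$. This proves both upper bounds. By (9), it also gives $R\ge G/3$.

*Growth while the amplitude is small.* Suppose $\|x\|\le b\le a_*$ on $[s,t]$. Put $g'=ge^{-b^2}$ and $\gamma'=g'(1+\eta)$. By (9), on this interval $R$ dominates the kernel $A=g'\Gamma_{e^{-b^2}}$. This kernel satisfies $A=g'G+\eta g'GRA\ge g'G+\eta g'GA^2$. Hence $R\ge R_*$, where $R_*$ is the convolution kernel given by the minimal solution of
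$$R_*=g'G+\eta g'GR_*^2 .$$

Let $\Sigma$ be the continuous-time walk on $\mathbb Z$, started at $0$, that jumps up at rate $g'$ and down at rate $\eta g'$. Conditioning on the first jump shows that $e^{-(\gamma'-1)u}R_*(u)$ is the density of the hitting time of $1$. By the hitting time theorem for walks with unit upward steps,
$$R_*^n(u)=e^{(\gamma'-1)u}\,\frac nu\,\mathbb P(\Sigma_u=n).$$
For $u\ge1$ we have $\mathbb P(1\le\Sigma_u\le\kappa u)\ge1/\kappa$. So for some $n\ge1$ we have $R_*^n(u)\ge\kappa^{-1}u^{-2}e^{(\gamma'-1)u}$.

By (7), the positivity of $C$, and $R\ge G/3$,
$$\|w_t\|\ge\|GR^{n+1}m(t)\|\ge\tfrac13\|GR^nw(t)\|\ge\tfrac13\,(GR_*^nG)(t-s)\,\|w_s\| .$$
Since $R_*^n(u')\ge e^{-(u'-u)}R_*^n(u)$ for $u'\ge u$, we have $(GR_*^nG)(u+1)\ge R_*^n(u)/(2e)$. Therefore
$$\|w_t\|\ge\frac{e^{(\gamma e^{-b^2}-1)(t-s)}}{\kappa\,(1+t-s)^2}\,\|w_s\|. \tag{23}$$
For $t-s\le2$ this follows instead from $\|w_t\|\ge e^{-(t-s)}\|w_s\|$.

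*Lower bounds.* Let $L=\kappa\varepsilon^{-1}\log(1/\varepsilon)$ with a large $\kappa$. Choose $T_1\ge1$ such that $\|x_t\|\le3\sqrt\varepsilon$ and $\sigma e^{-t}+\nu\le\sqrt\varepsilon/4$ for $t\ge T_1$. By (23) with $b=3\sqrt\varepsilon$, after $T_1$ the norm $\|w\|$ loses at most a factor $\varepsilon^\kappa$ over any interval of length at most $L$.

Let $s\ge T_1$. If $\|x\|\le\sqrt\varepsilon/2$ on $[s,s+L]$, then $\gamma e^{-\varepsilon/4}-1\ge\varepsilon/2$, and (23) gives $\|w_{s+L}\|\ge2\|w_s\|$. Otherwise (22) gives $\|w_u\|\ge\sqrt\varepsilon/8$ at some $u\in[s,s+L]$. In both cases,
$$\|w_{s+L}\|\ge\min\{2\|w_s\|,\ \varepsilon^\kappa\}.$$

By (7), $\|w_1\|\ge\sigma g^{-1}(GR)(1,0)\ge\sigma/(6e)$. Hence $\|w_t\|\ge c$ for $t\ge1$, and $\|w_t\|\ge\varepsilon^\kappa$ after some time $T_0\ge T_1$ independent of $\nu$. Finally, $a_t\ge\|Rm(t)\|\ge\|w_t\|/3$. $\square$

### A.3 Proof of Lemma 6

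Fix a large integer $Q$, and then a larger integer $k_*$. Let $n'$ be the largest multiple of $Q^{k_*}$ not exceeding $n$. Take $n_0$ so large that $n'\ge15n/16$.

For $k\le k_*$, divide the first $n'$ steps of a sequence into blocks of $Q^k$ steps. The *speed* of a block is the time it spans, divided by $Q^k$. The mean speed is at most $2H$.

Let $\Phi_k$ be the mean of $\sqrt{1+\text{speed}}$ over the blocks of level $k$. By concavity, $\Phi_k$ is nondecreasing in $k$ and lies in $[1,\sqrt{1+2H}]$. So some $k<k_*$ satisfies
$$\Phi_{k+1}-\Phi_k\le\sqrt{1+2H}/k_* .$$
Put $\omega=Q^k$, and let $\Omega=\{1,Q,\dots,Q^{k_*-1}\}$.

Call a block of level $k+1$ *regular* if its speed is at most $20H$ and the speeds of its $Q$ sub-blocks differ from it by at most $1/Q$. At most a tenth of the blocks have speed above $20H$. For any other irregular block, strict concavity and compactness bound the gap in Jensen's inequality from below by a positive constant depending only on $Q$ and $H$. For $k_*$ large, at most another tenth of the blocks are of this kind. The regular blocks thus contain at least $\frac45n'\ge\frac34n$ steps.

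Record which blocks of level $k+1$ are regular, together with the endpoints of all these blocks, rounded down to multiples of $\omega$. In a regular block, the endpoints of the sub-blocks lie within $\omega$ of the linear interpolation of the true endpoints. They therefore lie within $2\omega$ of points determined by the record. Each sub-block is then contained in an interval of length at most $25H\omega$ determined by the record. So the record defines a tube containing the sequence.

There are $b=n'/(Q\omega)$ blocks. The rounded endpoints form a monotone sequence of $b+1$ values, chosen among at most $2HQb+2$. The number of records is thus at most
$$2^b\binom{2HQb+b+2}{b+1}\le(24HQ)^{2b}.$$
This is at most $e^{c_2n/\omega}$ once $2Q^{-1}\log(24HQ)\le c_2$. $\square$

## References

1. A. Auffinger, R. Biswas. Langevin dynamics of non-reciprocally coupled spherical spin glasses. arXiv:2610.38230.
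2. G. Ben Arous, A. Guionnet. Large deviations for Langevin spin glass dynamics. *Probab. Theory Relat. Fields* 102 (1995).
3. T. Cabana, J. Touboul. Large deviations, dynamics and phase transitions in large stochastic heterogeneous neural networks. arXiv:1302.6951.
4. M. Celentano, C. Cheng, A. Montanari. The high-dimensional asymptotics of first order methods with random data. arXiv:2112.07572.
5. D. G. Clark. Lyapunov spectrum of random neural networks. arXiv:2610.12426.
6. A. Crisanti, H. Sompolinsky. Dynamics of spin systems with randomly asymmetric bonds: Langevin dynamics and a spherical model. *Phys. Rev. A* 36 (1987).
7. R. Datko. Uniform asymptotic stability of evolutionary processes in a Banach space. *SIAM J. Math. Anal.* 3 (1972).
8. O. Faugeras, J. MacLaurin, E. Tanré. The mean-field limit of a network of Hopfield neurons with correlated synaptic weights. arXiv:1901.10248.
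9. S. Fournier, P. Urbani. Chaos in high-dimensional dynamical systems with tunable non-reciprocity. arXiv:2601.04702.
10. M.-Y. Gueddari, W. Hachem, J. Najim. Elliptic approximate message passing and an application to theoretical ecology. arXiv:2402.08271.
11. U. Haagerup. An example of a non nuclear C\*-algebra, which has the metric approximation property. *Invent. Math.* 50 (1979).
12. J. J. Hopfield. Neurons with graded response have collective computational properties like those of two-state neurons. *Proc. Natl. Acad. Sci. USA* 81 (1984).
13. H. Lacoin. New bounds for the free energy of directed polymers in dimension 1+1 and 1+2. *Commun. Math. Phys.* 294 (2010).
14. D. Martí, N. Brunel, S. Ostojic. Correlations between synapses in pairs of neurons slow down dynamics in randomly connected neural networks. *Phys. Rev. E* 97, 062314 (2018).
15. C. Martorell, R. Calvo, A. Annibale, M. A. Muñoz. Dynamically selected steady states and criticality in non-reciprocal networks. arXiv:2312.12039.
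16. L. D. Pitt. Positively correlated normal variables are associated. *Ann. Probab.* 10 (1982).
17. H. Sompolinsky, A. Crisanti, H. J. Sommers. Chaos in random neural networks. *Phys. Rev. Lett.* 61 (1988).
18. S. Song, P. J. Sjöström, M. Reigl, S. Nelson, D. B. Chklovskii. Highly nonrandom features of synaptic connectivity in local cortical circuits. *PLoS Biol.* 3 (2005).
19. G. Yang. Tensor programs III: Neural matrix laws. arXiv:2009.10685.
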